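\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\K}{\mathsf K}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title{A spectral characterization of geometric graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Spielman and Teng (1996) used sphere packings to bound Laplacian eigenvalues. Benjamini and Curien (2011) asked for necessary and sufficient conditions for a graph to be packable in $\R^d$. We show that an eigenvalue bound is the only obstruction to a packing by fat bodies, up to an arbitrarily small loss in the exponent. If $d\geq3$, $1<p<d$, and every $n$-vertex subgraph of a finite graph $G$ has $\ell_p$ spectral gap $O(1/n)$, then $G$ is the tangency graph of interior-disjoint, uniformly fat bodies in $\R^d$. Conversely, every such tangency graph satisfies the bound with $p=d$. When the degrees are bounded, one can use nearly touching balls instead, and a bounded subdivision of $G$ is the tangency graph of a sphere packing in $\R^{d+1}$. As a consequence, the graphs excluding any fixed minor can be packed by uniformly fat bodies in $\R^3$.
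\end{abstract}

\section{Introduction}

Koebe's theorem \cite{Koe36} identifies the finite graphs that can be packed by disks: they are the planar graphs. A counterpart in dimension $d\geq 3$ has been missing, even if one is generous about the shape of the bodies and the meaning of tangency. Benjamini and Schramm \cite{BS13} asked which graphs can be packed by approximately round bodies in $\R^d$. Benjamini and Curien \cite[Question 1]{BC11} asked for necessary and sufficient conditions for sphere packability, and for a natural family of packable graphs.

Several necessary conditions are known. Geometric graphs in $\R^d$ have separators of size $O(n^{1-1/d})$ \cite{MTTV97,MTTV98}, small Laplacian eigenvalues \cite{ST07}, and a restricted nonlinear potential theory \cite{BS13,BC11,Lee18}. Other features of planar graphs do not survive. Benjamini and Papasoglu \cite{BP11} found annular separators of linear size in planar graphs of uniform polynomial growth, whereas Ebrahimnejad and Lee \cite{EL21} showed that for sphere packings in $\R^3$ no fixed power of the radius suffices. This leaves the question of what a $d$-dimensional representation does say about a graph. We show that a single inequality accounts for essentially all of it.

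\medskip\noindent
{\bf Eigenvalues of subgraphs.}
Let $H$ be a finite graph and $p>1$. A weight $\omega:V(H)\to[0,\infty)$ \emph{controls} a function $f$ on $V(H)$ if
\[
|f(u)-f(v)|\leq\omega(u)+\omega(v),\qquad\forall uv\in E(H).
\]
The \emph{energy} $\cE_H(f)$ is the minimum of $\sum_v\omega(v)^p$ over such weights. Define the \emph{$\ell_p$ spectral gap} of $H$, and its hereditary version for a possibly infinite graph $G$, by
\[
\gamma_p(H):=\min_{\substack{f:V(H)\to\R\\ \text{nonconstant}}}\frac{\cE_H(f)}{\min_{c\in\R}\sum_v|f(v)-c|^p},
\qquad
\K_p(G):=\sup_H\ |V(H)|\,\gamma_p(H).
\]
The supremum is over finite induced subgraphs of $G$ with at least two vertices.

These are familiar quantities. Up to a factor of two, $\gamma_2$ is the one-dimensional form of Roch's relaxation of vertex expansion \cite{Roc05,Spa25}. If $H$ has maximum degree $\Delta$, its second Laplacian eigenvalue satisfies
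\begin{equation}\label{eq:fiedler}
2\gamma_2(H)\leq\lambda_2(H)\leq2\Delta\gamma_2(H).
\end{equation}
For bounded degrees, $\K_p(G)<\infty$ says that the $L^p$ Poincar\'e profile of Hume, Mackay, and Tessera \cite{HMT20} is $O(n^{1-1/p})$.

A \emph{body} is the closure of a nonempty, bounded, connected open subset of $\R^d$. We use the standard volumetric notion of roundness (see, e.g., \cite{HQ17}): a body $W$ is \emph{$\alpha$-fat} if
\[
\vol(W\cap B(x,r))\geq\alpha\vol(B(x,r)),\qquad\forall x\in W,\ 0<r\leq\diam W.
\]
A family of bodies has \emph{ply at most $k$} if no point lies in more than $k$ of them. When the bodies are interior-disjoint, their intersection graph is called their \emph{tangency graph}.

\begin{theorem}[Packing by fat bodies]\label{thm:main1}
Let $d\geq2$, $1<p<d$, and $K\geq1$, and let $G$ be a finite graph with $\K_p(G)\leq K$.
\begin{enumerate}
\item $G$ is a subgraph of the intersection graph of $\alpha$-fat bodies in $\R^d$ with ply at most $CK$, where $\alpha>0$ and $C$ depend only on $p$ and $d$.
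\item If $d\geq3$, then $G$ is the tangency graph of interior-disjoint $\alpha'$-fat bodies in $\R^d$, where $\alpha'>0$ depends only on $p$, $d$, and $K$.
\end{enumerate}
Conversely, if $G$ is a subgraph of the intersection graph of $\alpha$-fat bodies in $\R^d$ with ply at most $k$, then $\K_d(G)\leq C_d\,k/\alpha$.
\end{theorem}

No assumption is made on the degrees. The bodies we construct are finite unions of cubes. The converse needs the ply bound only almost everywhere, so it applies to the packings in (2) with $k=1$.

When the degrees are bounded, we can use round balls. Call $G$ \emph{$A$-coarsely sphere-packed in $\R^d$} if there are interior-disjoint Euclidean balls, with centers $x_v$ and radii $\rho_v$, such that
\[
\|x_u-x_v\|_2\leq A\min(\rho_u,\rho_v),\qquad\forall uv\in E(G).
\]
Such a graph is a subgraph of an overlap graph in the sense of \cite{MTTV98}. As in \cite{BC11,EL21}, a graph is \emph{$M$-uniformly sphere-packed} if it is the tangency graph of interior-disjoint balls in which tangent balls have radii within a factor $M$. We write $[G]_m$ for the graph in which every edge of $G$ has become a path with $m$ edges. An $M$-uniform packing of $[G]_m$ restricts to a $2mM^m$-coarse packing of $G$.

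\begin{theorem}[Packing by spheres]\label{thm:main2}
Let $d\geq2$ and $1<p<d$. Let $G$ be a connected graph, finite or infinite, with degrees at most $\Delta$ and $\K_p(G)\leq K$. There are $A,m,M$, depending only on $p,d,\Delta,K$, such that:
\begin{enumerate}
\item $G$ is $A$-coarsely sphere-packed in $\R^d$.
\item $[G]_m$ is $M$-uniformly sphere-packed in $\R^{d+1}$.
\end{enumerate}
Conversely, a graph $G$ that is coarsely sphere-packed in $\R^d$ has bounded degrees and $\K_d(G)<\infty$.
\end{theorem}

Let $p(G):=\inf\{p>1:\K_p(G)<\infty\}$. For bounded degrees, this is the critical exponent studied in \cite{HM25}. Theorem \ref{thm:main2} shows that a connected graph $G$ has a subdivision $[G]_m$ that is uniformly sphere-packed in some Euclidean space \emph{if and only if} its degrees are bounded and $p(G)<\infty$. In that case, the least $d\geq2$ for which $G$ is coarsely sphere-packed in $\R^d$ satisfies
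\[
\lceil p(G)\rceil\leq d\leq\lfloor p(G)\rfloor+1,
\]
and so is determined exactly unless $p(G)$ is an integer.

The threshold $p=d$ cannot be moved in either direction. Indeed, by \cite{HMT20}, one has $\K_p(\Z^d)=\infty$ for $p<d$, and the exponents $p(G)$ of bounded-degree graphs are dense in $(1,\infty)$. We do not address sufficiency at the endpoint $p=d$. The extra dimension in Theorem \ref{thm:main2}(2) is needed when $d=2$, because of nonplanar graphs, and we leave open whether it is needed for $d\geq3$.

Biswal, Lee, and Rao \cite{BLR10} proved eigenvalue bounds for minor-free graphs by intrinsic methods, with no geometric representation at hand. Their bounds now yield one.

\begin{corollary}[Packable families]\label{cor:families}
The following hold, with constants depending only on the stated parameters.
\begin{enumerate}
\item Every finite $K_h$-minor-free graph is the tangency graph of interior-disjoint $\alpha(h)$-fat bodies in $\R^3$.
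\item Suppose that $G$ is connected, has degrees at most $\Delta$, and every induced subgraph with $n\geq2$ vertices has $\lambda_2\leq K/n$. Then $G$ is coarsely sphere-packed in $\R^3$, and some $[G]_m$ is uniformly sphere-packed in $\R^4$.
\item Suppose that $G$ is connected and its balls of radius $R\geq1$ have at most $CR^k$ vertices. Then $G$ is coarsely sphere-packed in $\R^d$ for every $d>\max(k,1)$.
\end{enumerate}
\end{corollary}

Part (2) is a converse to the Spielman--Teng bound for planar graphs. It covers bounded-degree minor-free graphs \cite{BLR10} and bounded-degree string graphs \cite{Lee17}. The closest earlier representation theorems we know of concern particular classes. Minor-free graphs are touching graphs of comparable boxes, in a dimension that depends on the excluded minor \cite{DGL22}. Graphs of polynomial growth embed in lattices whose dimension depends on the growth rate \cite{KL07}. There is also an analogy with the description of conformal dimension by moduli of curve families \cite{KL04,Car13}. In that setting a doubling metric is given and is then deformed, while here the ambient geometry has to be built from the graph.

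\medskip\noindent
{\bf Preliminaries.}
On $\R^d$, the symbols $|\cdot|$, $\diam$, $\dist$, the closed ball $B(x,r)$, and the Hausdorff distance $d_{\mathcal H}$ all refer to the $\ell_\infty$ norm. (Using the Euclidean norm $\|\cdot\|_2$ changes fatness only by a factor depending on $d$.) For an integer $k$, a ball of radius $kr$ is covered by $k^d$ balls of radius $r$. An \emph{$r$-cube} is a closed cube of the grid $r\Z^d$. A finite union of $r$-cubes is a body exactly when it is connected through shared facets.

We write $a\lesssim_{p,d}b$ if $a\leq Cb$ with $C$ depending only on the subscripts, and $t_+:=\max(t,0)$. If $f$ equals $0$ on at least $a$ vertices of $H$ and equals $1$ on at least $a$ vertices, then
\begin{equation}\label{eq:test}
\gamma_p(H)\leq2^{p-1}\cE_H(f)/a.
\end{equation}
Taking the indicator of one vertex shows that $\gamma_p(H)\leq2^{p-1}$ always.

\section{Drawings and their loads}

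Until the end of Section \ref{sec:load}, fix $d\geq2$, $1<p<d$, $K\geq1$, and a finite graph $G=(V,E)$ with $\K_p(G)\leq K$. Let $\Sigma\subseteq\R^d$ be the set of points with at least one integer coordinate. Thus $r\Sigma$ is the union of the boundaries of the $r$-cubes.

\begin{definition}[Drawing]
A \emph{drawing} $D=(X,b)$ assigns to each $v\in V$ a nonempty, compact, connected set $X_v\subseteq\R^d$ of measure zero and a positive number $b(v)\geq\diam X_v$, in such a way that $X_u\cap X_v\neq\emptyset$ for every $uv\in E$. Its \emph{load at scale $r$} is
\[
L_r(D):=\sup_{x\in\R^d}\ \sum_{v\,:\,X_v\cap B(x,r)\neq\emptyset}\min\left(1,\frac{b(v)}r\right)^p.
\]
\end{definition}

We begin with all of $G$ at a single point and pull it apart one scale at a time, keeping the load bounded. Passing from scale $1$ to scale $\lambda$ multiplies the contribution of a tiny vertex by $\lambda^{-p}$. A random perturbation, however, sends that vertex to a given ball of radius $\lambda$ with probability only $O(\lambda^d)$. Since $p<d$, the old load shrinks, and this makes room for the energy of the perturbation itself. The scheme is modeled on the construction of tree decompositions from balanced separators \cite{RS86}, in which each new separator is chosen to split the boundary accumulated so far.

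\subsection{The construction}\label{sec:construction}

The argument rests on three lemmas, whose proofs we postpone. The first, proved in Section \ref{sec:energy}, is the only place where the hypothesis on $G$ is used directly.

\begin{lemma}[Balanced functions]\label{lem:balanced}
There is $\kappa=\kappa(p)>0$ with the following property. For every probability measure $\mu$ on $V$ whose atoms are at most $1/2$, there is $f:V\to[0,1]$ with
\[
\cE_G(f)\lesssim_pK,\qquad\mu(f=0)\geq\kappa,\qquad\mu(f=1)\geq\kappa.
\]
\end{lemma}

The other two are proved in Section \ref{sec:load}, the last with the help of Lemma \ref{lem:balanced}. They are stated at scale $1$ and will be applied after rescaling.

\begin{lemma}[Projection]\label{lem:project}
There is $C_1=C_1(p,d)\geq1$ such that for every drawing $D=(X,b)$, there is a drawing $D'=(X',b')$ with $b'\geq b$ and
\[
X'_v\subseteq\Sigma,\qquad d_{\mathcal H}(X_v,X'_v)\leq1\quad\forall v\in V,\qquad L_1(D')\leq C_1L_1(D).
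\]
\end{lemma}

\begin{lemma}[Spreading]\label{lem:spread}
For every $\eta\in(0,1)$ there are $\lambda\in(0,\frac1{100}]$ with $1/\lambda\in4\Z$ and $C_2\geq1$, both depending only on $p,d,\eta$, for which the following holds. Suppose that $N\geq C_2K$, and that $D=(X,b)$ is a drawing with $L_1(D)\leq N$ whose sets lie in $\frac12\Sigma$. Then there is a drawing $D'=(X',b')$ with $b'\geq b$ and
\[
d_{\mathcal H}(X_v,X'_v)\leq\tfrac1{10}\quad\forall v\in V,\qquad L_\lambda(D')\leq\eta N.
\]
\end{lemma}

From these we obtain a slightly more precise form of Theorem \ref{thm:main1}(1).

\begin{theorem}[Bodies of bounded ply]\label{thm:ply}
There are $\alpha=\alpha(p,d)>0$, a number $r>0$, and $\alpha$-fat bodies $\{W_v:v\in V\}$ of ply $\lesssim_{p,d}K$, such that each $W_v$ is a union of $r$-cubes, and $W_u$ and $W_v$ share an $r$-cube whenever $uv\in E$.
\end{theorem}

\begin{proof}
Put $\Lambda:=2^d$, take $\lambda$ and $C_2$ from Lemma \ref{lem:spread} with $\eta:=1/(C_1\Lambda)$, and set $N:=C_2K$ and $r_j:=\lambda^j$. We construct drawings $D_j=(X^j,b_j)$ such that
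\[
X^j_v\subseteq r_j\Sigma,\qquad L_{r_j}(D_j)\leq N,\qquad b_{j+1}\geq b_j.
\]
Start with $X^0_v:=\{0\}$ and $b_0(v):=\frac12|V|^{-1/p}$.

Call $v$ \emph{large at stage $j$} if $b_j(v)\geq r_j$. Say that $v$ \emph{owns} an $r_j$-cube $Q$ if $v$ is large at stage $j$ and $X^j_v$ meets $Q$. By the load bound, a cube has at most $N$ owners. We obtain $D_{j+1}$ in three steps.
\begin{enumerate}
\item For each $r_j$-cube $Q$ owned by $v$, add $Q\cap\frac{r_j}2\Sigma$ to $X^j_v$. This set is connected and contains both $\partial Q$ and the center of $Q$. Call the result $\tilde X^j_v$, and triple $b_j(v)$ if $v$ is large. We get a drawing in $\frac{r_j}2\Sigma$. Each set has grown by distance at most $r_j$, so the load at scale $r_j$ is at most $\Lambda N$.
\item Apply Lemma \ref{lem:spread} at scale $r_j$. The load at scale $r_{j+1}$ is now at most $N/C_1$.
\item Apply Lemma \ref{lem:project} at scale $r_{j+1}$.
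\end{enumerate}
These steps move the sets by at most $r_j$, $r_j/10$, and $r_{j+1}$, respectively. Hence for $i>j$,
\begin{equation}\label{eq:drift}
d_{\mathcal H}(X^j_v,X^i_v)\leq3r_j,\qquad d_{\mathcal H}(\tilde X^j_v,X^i_v)\leq\frac{r_j}{10}+4r_{j+1}<\frac{r_j}4-r_{j+1}.
\end{equation}

Let $j(v)\geq1$ be the first stage at which $v$ is large; it remains large afterwards. Fix $J>\max_vj(v)$. For $j<J$, the \emph{core} $Q^*$ of an $r_j$-cube $Q$ is the concentric cube of side $r_j/2$. The core of an $r_J$-cube is the whole cube. Let $W_v$ be the union of the cores of all cubes owned by $v$ at stages $j\leq J$. Since $1/\lambda\in4\Z$, this is a union of $r_J$-cubes.

\smallskip\noindent\emph{Connectivity and adjacency.}
The connected set $X^J_v$ lies in the interior of $W_v$, because $W_v$ contains every $r_J$-cube that meets it. By \eqref{eq:drift}, it also meets the core of every cube owned by $v$ at a stage $j<J$, since the center of that cube lies in $\tilde X^j_v$. So $W_v$ is a body. If $uv\in E$, then an $r_J$-cube containing a point of $X^J_u\cap X^J_v$ belongs to both $W_u$ and $W_v$.

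\smallskip\noindent\emph{Ply.}
Suppose that $j<i$, that $u$ does not own the $r_j$-cube $Q$, and that $u$ owns the $r_i$-cube $Q'$. Then
\begin{equation}\label{eq:cores}
Q'\cap Q^*=\emptyset.
\end{equation}
Indeed, $\tilde X^j_u$ avoids the interior of $Q$, so its distance to $Q^*$ is at least $r_j/4$. On the other hand, every point of $Q'$ is at distance less than $r_j/4$ from $\tilde X^j_u$, by \eqref{eq:drift}.

Given $x\in\bigcup_vW_v$, consider the first stage $j$ at which $x$ lies in the core of an owned cube $Q$. If $j<J$, the cores at stage $j$ are disjoint, so \eqref{eq:cores} shows that only owners of $Q$ have bodies containing $x$. If $j=J$, then $x\in W_v$ implies that $X^J_v$ meets $B(x,r_J)$. In either case $x$ lies in at most $N$ bodies.

\smallskip\noindent\emph{Fatness.}
At stage $j(v)-1$, the set of $v$ has diameter less than $r_{j(v)-1}$, and by \eqref{eq:drift} all of $W_v$ lies within $4r_{j(v)-1}$ of it. Thus
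\begin{equation}\label{eq:diam}
\diam W_v\leq9r_{j(v)}/\lambda.
\end{equation}
Let $r\leq\diam W_v$, and let $x\in Q^*$, where $Q$ is an $r_i$-cube owned by $v$ and $i\leq J$. If $r\leq5r_i$, then $Q^*\cap B(x,r)$ contains a cube of side $r/10$. Otherwise, take the least $j\geq j(v)$ with $5r_j\leq r$. Then $j\leq i$, and $r\leq9r_j/\lambda$ by minimality or by \eqref{eq:diam}. Since $\dist(x,X^j_v)\leq4r_j$, the ball $B(x,r)$ contains an $r_j$-cube owned by $v$, whose core has side at least $\lambda r/18$. Therefore $W_v$ is $(\lambda/36)^d$-fat.
\end{proof}

\subsection{Bounded degrees and infinite graphs}

\begin{proof}[Proof of Theorem \ref{thm:main2}(1)]
Assume first that $G$ is finite. We run the preceding construction with $\Lambda:=2^d(1+\Delta)$ and one addition to Step 1: if $u$ is not large but has a large neighbor, raise $b_j(u)$ to $r_j$. Largeness and ownership at stage $j$ are still determined by $D_j$.

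If the set of such a vertex $u$ meets $B(x,r_j)$, then it is contained in $B(x,2r_j)$, so $u$ has a large neighbor $v$ for which $X^j_v$ meets $B(x,2r_j)$. There are thus at most $2^d\Delta N$ such vertices $u$, and the load after Step 1 is still at most $\Lambda N$. The rest of the argument is unchanged, and now
\begin{equation}\label{eq:ring}
|j(u)-j(v)|\leq1,\qquad\forall uv\in E.
\end{equation}

Choose a cube $Q_v$ owned by $v$ at stage $j(v)$. If $j(u)>j(v)$, then $u$ does not own $Q_v$, and \eqref{eq:cores} gives $Q_u\cap Q_v^*=\emptyset$. Hence any two of the cores $Q_v^*$ are equal or disjoint, and each is chosen by at most $N$ vertices. We can therefore place interior-disjoint Euclidean balls of radii $\rho_v:=r_{j(v)}/(4N)$ in the cores $Q_v^*\subseteq W_v$. For $uv\in E$, the bodies $W_u$ and $W_v$ meet, so \eqref{eq:diam} and \eqref{eq:ring} show that the centers satisfy
\[
\|x_u-x_v\|_2\leq72\sqrt d\,N\lambda^{-2}\min(\rho_u,\rho_v)=:A\min(\rho_u,\rho_v).
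\]

If $G$ is infinite, apply this to the subgraphs induced on larger and larger graph balls about a fixed vertex $o$, normalized so that $x_o=0$ and $\rho_o=1$. In an $A$-coarse packing, adjacent radii are within a factor $A$. So for each $v$, the pair $(x_v,\rho_v)$ stays in a compact subset of $\R^d\times(0,\infty)$. A diagonal subsequence converges to an $A$-coarse packing of $G$.
\end{proof}

The tangency assertions in Theorems \ref{thm:main1} and \ref{thm:main2} are proved in Section \ref{sec:tangency}, and the converse assertions in Section \ref{sec:converse}.

\section{Energy analysis}\label{sec:energy}

We prove Lemma \ref{lem:balanced} in two steps. The first treats the counting measure on a subgraph, with energy measured inside that subgraph.

\subsection{Balanced functions for counting measure}

Set $C_0:=3\cdot8^p$ and $c_0:=1/(4C_0)$.

\begin{lemma}\label{lem:bump}
Let $H$ be an induced subgraph of $G$ with $n\geq2$ vertices. There is $\phi:V(H)\to[0,1]$ such that $a:=|\phi^{-1}(1)|\geq1$ and
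\[
|\supp\phi|\leq\min(n/2,C_0a),\qquad\cE_H(\phi)\leq C_0Ka/n.
\]
\end{lemma}

\begin{proof}
Take a function attaining $\gamma_p(H)$, subtract a median, and keep whichever of the positive and negative parts has the larger $\ell_p$ norm. This gives a nonzero $g\geq0$ with $|\supp g|\leq n/2$, controlled by a weight with $\sum\omega^p\leq\frac{2K}n\sum g^p$. For $j\in\Z$, put
\[
\phi_j:=\min(1,(2^{-j}g-1)_+),\qquad a_j:=|\{g\geq2^j\}|.
\]
Then $|\supp\phi_j|\leq a_j$ and $|\phi_j^{-1}(1)|=a_{j+1}$.

Let $\ell_j(v)$ be the length of $[g(v)-\omega(v),g(v)+\omega(v)]\cap[2^j,2^{j+1}]$. For an edge $uv$, the intervals about $g(u)$ and $g(v)$ cover the segment between these values, so $2^{-j}\ell_j$ controls $\phi_j$. As $\sum_j\ell_j(v)\leq2\omega(v)$, we get $\sum_j2^{jp}\cE_H(\phi_j)\leq2^p\sum\omega^p$.

With $Z:=\sum_j2^{jp}a_{j+1}\in(0,\infty)$, we have $\sum_j2^{jp}a_j=2^pZ$ and $\sum g^p\leq4^pZ$. Consequently,
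\[
\sum_j2^{jp}\left(a_j+\frac nK\cE_H(\phi_j)\right)\leq(2^p+2\cdot8^p)Z\leq C_0\sum_j2^{jp}a_{j+1}.
\]
Some $j$ with $a_{j+1}>0$ therefore has $a_j+\frac nK\cE_H(\phi_j)\leq C_0a_{j+1}$, and we take $\phi:=\phi_j$.
\end{proof}

\begin{lemma}\label{lem:counting}
Let $H$ be an induced subgraph of $G$ with $n\geq2$ vertices. There is $f:V(H)\to[0,1]$ with $\cE_H(f)\leq2C_0K$ that takes each of the values $0$ and $1$ at least $c_0n$ times.
\end{lemma}

\begin{proof}
Start with $f=0$. While $|f^{-1}(1)|<c_0n$, the graph $H':=H-f^{-1}(1)$ has at least $\max(2,n/2)$ vertices. Apply Lemma \ref{lem:bump} to $H'$ and replace $f$ by $\max(f,\phi)$ on $H'$.

The new function is controlled by the pointwise maximum of the optimal weights for $f$ and $\phi$, because differences along edges between $f^{-1}(1)$ and $H'$ can only decrease. So a step that increases $|f^{-1}(1)|$ by $a$ increases the energy by at most $2C_0Ka/n$, and the size of the support by at most $\min(n/2,C_0a)$.

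At the end, the energy is at most $2C_0K$ and $|f^{-1}(1)|\geq c_0n$. The support had at most $C_0c_0n=n/4$ vertices before the last step, and so has at most $3n/4$ after it.
\end{proof}

\subsection{Balanced functions for general measures}

Lemma \ref{lem:balanced} is an $\ell_p$ analog of the theorem of Dvo\v r\'ak and Norin \cite{DN19} that treewidth is linear in the separation number. As in their proof, we look for a subgraph whose counting measure is well linked to the given measure. We find it by solving an obstacle problem, in the spirit of the divisible sandpile \cite{LP09}. The dual solution is a flow that spreads $\mu$ over the subgraph. The primal solution is a cutoff that lets us extend functions from the subgraph to $G$.

\begin{proof}[Proof of Lemma \ref{lem:balanced}]
Put $\kappa:=c_0/16$ and $t:=2C_0K(48p/c_0)^p$. By rescaling and truncation, it suffices to find $h:V\to\R$ and $\tau\in\R$ with
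\begin{equation}\label{eq:goal}
\cE_G(h)\lesssim_pK,\qquad\mu(h\leq\tau)\geq\kappa,\qquad\mu(h\geq\tau+\tfrac18)\geq\kappa.
\end{equation}

\smallskip\noindent\emph{The obstacle problem.}
For $s\in[0,2t]$, minimize the convex function
\[
\sum_v\omega(v)^p+s\sum_vg(v)-t\int g\,d\mu
\]
over $g:V\to[0,1]$ and weights $\omega$ controlling $g$. Every minimizer has $\omega\leq1$. For $s=0$ every minimizer has $\int g\,d\mu=1$, and for $s=2t$ every minimizer has $g=0$.

The set of $s$ admitting a minimizer with $\int g\,d\mu\geq1/2$ is closed, as is the set of $s$ admitting one with $\int g\,d\mu\leq1/2$. These sets are nonempty and cover $[0,2t]$, so they intersect. By convexity, some $s>0$ has a minimizer $(g,\omega)$ with $\int g\,d\mu=1/2$. Fix it. Comparison with $(0,0)$ gives
\begin{equation}\label{eq:omega}
\sum_v\omega(v)^p\leq t.
\end{equation}

Since $g$ has mean $1/2$, both $\mu(g\geq3/8)$ and $\mu(g\leq5/8)$ are at least $1/8$. If $\mu(g\leq1/4)\geq\kappa$ or $\mu(g\geq3/4)\geq\kappa$, then $h:=g$ satisfies \eqref{eq:goal}. So assume that
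\begin{equation}\label{eq:concentrated}
\mu(g\leq\tfrac14)<\kappa,\qquad\mu(g\geq\tfrac34)<\kappa.
\end{equation}
Then $\mu(0<g<1)>1/2$. In particular, $S:=\{g>0\}$ has at least two vertices.

\smallskip\noindent\emph{The flow.}
The constraints are linear and the objective is continuously differentiable. Hence there are Lagrange multipliers $\theta(u,v)\geq0$ for the constraints $g(u)-g(v)\leq\omega(u)+\omega(v)$, indexed by oriented edges and vanishing unless the constraint is tight. Write $\dv\theta(v):=\sum_u(\theta(v,u)-\theta(u,v))$. The optimality conditions are
\begin{align}
\textstyle\sum_u(\theta(u,v)+\theta(v,u))&\leq p\,\omega(v)^{p-1}&&\text{for all }v,\label{eq:kkt1}\\
s+\dv\theta(v)&\leq t\mu(v)&&\text{if }g(v)>0,\label{eq:kkt2}\\
s+\dv\theta(v)&\geq t\mu(v)&&\text{if }g(v)<1.\label{eq:kkt3}
\end{align}
If $\theta(u,v)>0$, then $\omega(u)>0$ by \eqref{eq:kkt1}, and tightness gives $g(u)>g(v)$. Thus no flow enters a vertex where $g=1$, and no flow leaves a vertex outside $S$. By \eqref{eq:kkt3}, each vertex outside $S$ receives at most $s$ units of flow.

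For $v\in S$, let $a(v):=\sum_{u\notin S}\theta(v,u)$. Every $S'\subseteq S$ has at least $\sum_{v\in S'}a(v)/s$ neighbors outside $S$. By Hall's theorem, there are pairwise disjoint sets $T_v\subseteq V\setminus S$ of neighbors of $v$ with $|T_v|=\lfloor a(v)/s\rfloor$. Define
\[
T:=\bigcup_{v\in S}T_v,\qquad H:=G[S\cup T],\qquad n:=|S|+|T|.
\]
The quantity $s+\dv\theta(v)$ equals $t\mu(v)$ when $0<g(v)<1$, and is positive when $g(v)=1$. Summing it over $S$ yields
\begin{equation}\label{eq:size}
\frac t2\leq s|S|+\sum_{v\in S}a(v)\leq2s|S|+s|T|\leq2sn.
\end{equation}

\smallskip\noindent\emph{Comparing the two measures.}
Let $\phi:V(H)\to[0,1]$ be controlled on $H$ by a weight $w$. Multiplying \eqref{eq:kkt2} by $\phi(v)$ and summing over $S$ gives
\[
s\sum_S\phi+\sum_Sa\phi\leq t\int_S\phi\,d\mu+\sum_{u,v\in S}\theta(u,v)\,(w(u)+w(v)).
\]
Since $\phi(u)\leq\phi(v)+w(v)+w(u)$ for $u\in T_v$, we also have
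\[
s\sum_T\phi\leq\sum_Sa\phi+\sum_Saw+s\sum_Tw.
\]
Adding these inequalities and using \eqref{eq:kkt1}, we obtain
\[
s\sum_{V(H)}\phi\leq t\int_S\phi\,d\mu+p\sum_S\omega^{p-1}w+s\sum_Tw.
\]
Let $q:=p/(p-1)$. By \eqref{eq:omega} and \eqref{eq:kkt1},
\[
s^q|T|\leq\sum_{v\in S}(s|T_v|)^q\leq\sum_{v\in S}a(v)^q\leq\sum_{v\in S}\left(p\,\omega(v)^{p-1}\right)^q\leq p^qt.
\]
H\"older's inequality now bounds each of $p\sum_S\omega^{p-1}w$ and $s\sum_Tw$ by $pt^{1/q}\|w\|_p$. Dividing by $t$ and using \eqref{eq:size}, we conclude that
\begin{equation}\label{eq:transfer}
\frac1{4n}\sum_{V(H)}\phi\leq\int_S\phi\,d\mu+2p\left(\frac{\cE_H(\phi)}t\right)^{1/p}.
\end{equation}

Let $f$ be the function on $H$ from Lemma \ref{lem:counting}, and apply \eqref{eq:transfer} to $(3f-2)_+$ and to $(1-3f)_+$. In both cases the left side is at least $c_0/4$, and the last term is at most $c_0/8$ by the choice of $t$. Therefore
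\[
\mu\{v\in S:f(v)>\tfrac23\}\geq2\kappa,\qquad\mu\{v\in S:f(v)<\tfrac13\}\geq2\kappa.
\]
Define $h:=\min(f,4g)$ on $S$ and $h:=0$ elsewhere. On an edge leaving $S$, the difference of $h$ is at most that of $4g$. So $h$ is controlled on $G$ by the maximum of $4\omega$ and the optimal weight for $f$ (extended by zero), and $\cE_G(h)\leq4^pt+2C_0K$. Finally, $\mu(h\leq1/3)\geq2\kappa$, and $\mu(h\geq2/3)\geq\kappa$ by \eqref{eq:concentrated}. This establishes \eqref{eq:goal}.
\end{proof}

\section{The load of a perturbed drawing}\label{sec:load}

\subsection{Projection to the skeleton}

We use the radial projection of Federer and Fleming \cite{FF60}.

\begin{proof}[Proof of Lemma \ref{lem:project}]
Let $N:=L_1(D)$. For each $v$, pick a point $x_v\in X_v$ and a unit cube $Q_v$ containing it. For each unit cube $Q$, choose $z_Q\notin\bigcup_vX_v$ in the concentric cube of side $1/2$ so that
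\begin{equation}\label{eq:ff}
\sum_{v\,:\,Q_v=Q,\ b(v)<1}\frac{b(v)^p}{|x_v-z_Q|^p}\lesssim_{p,d}N.
\end{equation}
A uniformly random point satisfies this bound in expectation, since $|z|^{-p}$ is locally integrable for $p<d$, and it avoids the null sets $X_v$ almost surely. So the choice is possible.

Let $\pi$ project each $Q\setminus\{z_Q\}$ radially from $z_Q$ onto $\partial Q$. This map is continuous, fixes $\Sigma$, and moves points by at most $1$. We claim that for $x\in Q$ and any $y$, both in the domain of $\pi$,
\begin{equation}\label{eq:pi}
|\pi(x)-\pi(y)|\leq41\,\frac{|x-y|}{|x-z_Q|}.
\end{equation}

Suppose first that $y\in Q$, and translate so that $z_Q=0$. The Minkowski functional $\chi$ of $Q$ is $4$-Lipschitz and satisfies $\chi(x)\geq|x|$. Since
\[
\pi(x)-\pi(y)=\frac{x-y}{\chi(x)}+\frac y{\chi(y)}\cdot\frac{\chi(y)-\chi(x)}{\chi(x)},
\]
we get \eqref{eq:pi} with constant $5$. Using a boundary point as the base point, it follows that $|\pi(x)-x'|\leq20|x-x'|$ for all $x'\in\partial Q$. If instead $y\notin Q$ lies in another cube $Q'$, then the segment $[x,y]$ contains points $x'\in\partial Q$ and $y'\in\partial Q'$. Hence $|\pi(x)-\pi(y)|\leq(20+1+20)|x-y|$, which proves \eqref{eq:pi}.

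Thus $X'_v:=\pi(X_v)$ and $b'(v):=82\,b(v)/|x_v-z_{Q_v}|$ define a drawing. If $X'_v$ meets $B(x,1)$, then $X_v$ meets $B(x,2)$. At most $2^dN$ such vertices have $b(v)\geq1$. The others have $x_v\in B(x,3)$, a ball that meets at most $8^d$ unit cubes, so their contribution to the load is bounded by \eqref{eq:ff}.
\end{proof}

\subsection{Random perturbations}

Define $\psi:\R^d\to[0,1]^d$ by applying $t\mapsto2\dist(t,\Z)$ to each coordinate. This map is $2$-Lipschitz. If $Z$ is uniform on $[0,1]^d$, then so is $\psi(Z+z)$ for every fixed $z\in\R^d$. We first use Lemma \ref{lem:balanced} to produce random labels of bounded energy that are independent for most pairs of vertices.

\begin{lemma}\label{lem:labels}
Let $\e\in(0,1)$ and $N\geq2/\e$, and let $\nu:V\to[0,1]$ have total mass $\nu(V)\leq N$. There are a random map $g:V\to[0,1]^d$, a deterministic weight $\beta$, and deterministic sets $A_u\subseteq V$ such that:
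\begin{enumerate}
\item $\beta$ always controls $g$, and $\sum\beta^p\lesssim_{p,\e}K$.
\item Each $g(v)$ is uniform on $[0,1]^d$.
\item For every $u\in V$, we have $\nu(A_u)\leq\e N$, and $g(u),g(v)$ are independent whenever $v\notin A_u$.
\end{enumerate}
\end{lemma}

\begin{proof}
We choose functions $f_1,f_2,\ldots:V\to[0,1]$ in turn. Call a pair $u,v$ \emph{split} if $|f_i(u)-f_i(v)|=1$ for one of the functions chosen so far. Suppose that some set $A$ with $\nu(A)>\e N$ contains no split pair. The normalized restriction of $\nu$ to $A$ has atoms at most $1/2$, and we add the function that Lemma \ref{lem:balanced} provides for it. This splits new pairs of total $\nu\otimes\nu$ mass at least $(\kappa\e N)^2$, so the process stops after at most $(\kappa\e)^{-2}$ steps.

The set $A_u:=\{v:|f_i(u)-f_i(v)|<1/2\text{ for all }i\}$ contains no split pair, and hence $\nu(A_u)\leq\e N$. Let $h_1,h_2,\ldots$ list the functions $\min(1,(4f_i-k)_+)$ for $k=0,1,2,3$. If $v\notin A_u$, then $\{h_j(u),h_j(v)\}=\{0,1\}$ for some $j$. With $Z_0,Z_1,\ldots$ independent and uniform on $[0,1]^d$, put
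\[
g(v):=\psi\Big(Z_0+\sum_jh_j(v)Z_j\Big).
\]
For (1), let $\beta$ be twice the sum of the optimal weights for the $h_j$. The term $Z_0$ gives (2). For (3), suppose that $h_j(u)=1$ and $h_j(v)=0$, and condition on all the variables except $Z_j$. Then $g(v)$ is determined, while $g(u)$ is still uniform.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:spread}]
We will choose $\lambda$ first, then $\e$, and then $C_2\geq2/\e$. Constants implicit in $\lesssim$ depend only on $p$ and $d$. Put
\[
\delta:=\min(1,d-p),\qquad\nu(v):=\min(1,b(v))^p,\qquad\nu'(v):=\min(1,b(v)/\lambda)^p\leq\lambda^{-p}\nu(v).
\]

\smallskip\noindent\emph{The new drawing.}
In this proof, $Q$ and $Q'$ range over the finitely many unit cubes that meet $\bigcup_vX_v$, and $Q'\sim Q$ means $Q'\cap Q\neq\emptyset$. The set $V_Q:=\{v:X_v\cap Q\neq\emptyset\}$ has $\nu(V_Q)\leq N$. Apply Lemma \ref{lem:labels} to $\nu\mathbf 1_{V_Q}$, independently for each $Q$, to get $g_Q$ and $\beta_Q$. Define
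\[
\sigma_Q:=\sum_{Q'\sim Q}\beta_{Q'},\qquad\tau_Q:=\sum_{Q'\sim Q}\sigma_{Q'}.
\]
Then $\sum_v\tau_Q(v)^p\leq C_\e K$, where $C_\e$ depends only on $p,d,\e$. With $\phi_Q(x):=(1-2\dist(x,Q))_+$, let
\[
T_v(x):=x+\frac1{10}\,\psi\Big(\sum_Q\phi_Q(x)\,g_Q(v)\Big).
\]
On $Q$ we have $\phi_Q=1$, and $\phi_{Q'}=0$ unless $Q'\sim Q$. At most $3^d$ terms of the sum are nonzero at any point, so $T_v$ is $\ell$-Lipschitz for $\ell:=3^{d+1}$.

For each edge $uv$, pick $x\in X_u\cap X_v$ and a cube $Q\ni x$. Then $|T_u(x)-T_v(x)|\leq\sigma_Q(u)+\sigma_Q(v)$. Cut the segment $[T_u(x),T_v(x)]$ into a closed piece of length at most $\sigma_Q(u)$ starting at $T_u(x)$ and a closed piece of length at most $\sigma_Q(v)$ ending at $T_v(x)$. Assign these pieces to $u$ and $v$, respectively. Let $X'_v$ be the union of $T_v(X_v)$ and the pieces assigned to $v$, and put
\[
b'(v):=\ell\,b(v)+2\max_{Q\,:\,v\in V_Q}\sigma_Q(v).
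\]
Lipschitz maps of $\R^d$ preserve null sets, so $D'=(X',b')$ is a drawing. For every $x'\in X'_v$, there are a cube $Q$ and a point $x\in X_v\cap Q$ with
\begin{equation}\label{eq:parent}
|x'-x|\leq\tfrac1{10},\qquad|x'-T_v(x)|\leq\sigma_Q(v).
\end{equation}
Since also $T_v(X_v)\subseteq X'_v$, we have $d_{\mathcal H}(X_v,X'_v)\leq1/10$. Moreover,
\begin{equation}\label{eq:newmass}
\min(1,b'(v)/\lambda)^p\lesssim\nu'(v)+(\tau_Q(v)/\lambda)^p,\qquad\forall v\in V_Q.
\end{equation}
Indeed, $\nu'(v)=1$ if $b(v)\geq1$, and otherwise every cube that meets $X_v$ touches $Q$.

\smallskip\noindent\emph{One cube.}
For $y\in\lambda\Z^d$, let $I_{Q,y}(v)$ be the indicator that $T_v(X_v\cap Q)$ meets $B(y,3\lambda)$, and set
\[
Y_{Q,y}:=\sum_{v\in V_Q}\nu'(v)I_{Q,y}(v).
\]
Condition on all $g_{Q'}$ with $Q'\neq Q$. Then $I_{Q,y}(v)$ is a function of $g_Q(v)$, and for each $x\in Q$ the point $T_v(x)$ is uniform on $x+[0,\frac1{10}]^d$.

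The set $X_v\cap Q$ has diameter at most $t:=\min(1,b(v))$. As it lies in $\frac12\Sigma$, it is contained in $3d$ axis-parallel hyperplanes. It therefore has a $\lambda$-net of size $\lesssim(1+t/\lambda)^{d-1}$. If $I_{Q,y}(v)=1$, then $T_v$ maps some net point into $B(y,(3+\ell)\lambda)$. Thus
\[
\mathbb E\left[\nu'(v)I_{Q,y}(v)\right]\lesssim\min(1,t/\lambda)^p\,(1+t/\lambda)^{d-1}\lambda^d\lesssim\lambda^\delta t^p=\lambda^\delta\nu(v).
\]
To check the second inequality, note that the middle expression is $\lesssim\lambda^{d-p}t^p$ when $t\leq\lambda$. When $\lambda<t\leq1$, it is $\lesssim\lambda t^{d-1}$, and $\lambda t^{d-1-p}\leq\max(\lambda,\lambda^{d-p})=\lambda^\delta$.

It follows that $\mathbb E\,Y_{Q,y}\leq C_3\lambda^\delta N$ for some $C_3=C_3(p,d)$. By Lemma \ref{lem:labels}(3), the variance of $Y_{Q,y}$ is at most $\lambda^{-2p}\e N^2$. Only $\lesssim\lambda^{-d}$ points $y$ are close enough to $Q$ for $Y_{Q,y}$ to be nonzero. By Chebyshev's inequality and a union bound, the event
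\[
\mathcal B_Q:=\left\{\max_yY_{Q,y}>(C_3+1)\lambda^\delta N\right\}
\]
has probability $\lesssim\e\lambda^{-d-2p-2\delta}$. The same bound then holds without the conditioning.

\smallskip\noindent\emph{All cubes.}
Given $\lambda$, choose $\e$ so that this probability is at most $1/(e\,5^d)$. The event $\mathcal B_Q$ is determined by $\{g_{Q'}:Q'\sim Q\}$, so it is mutually independent of all but at most $5^d-1$ of the other events. By the Lov\'asz Local Lemma \cite[Ch.~5]{AS16}, there is an outcome in which no $\mathcal B_Q$ occurs. Fix such an outcome.

Consider a ball $B(z,\lambda)$, and pick $y\in\lambda\Z^d$ with $|y-z|\leq\lambda$. If $X'_v$ meets this ball, then \eqref{eq:parent} provides a cube $Q$ with $v\in V_Q$ such that either $I_{Q,y}(v)=1$ or $\tau_Q(v)\geq\sigma_Q(v)>\lambda$. In both cases, by \eqref{eq:newmass}, the contribution of $v$ to the load is
\[
\lesssim\nu'(v)I_{Q,y}(v)+(\tau_Q(v)/\lambda)^p.
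\]
The cube $Q$ is one of the at most $2^d$ cubes meeting $B(z,\lambda+\frac1{10})$. Summing, we get
\[
L_\lambda(D')\leq C_4\left(\lambda^\delta N+\lambda^{-p}C_\e K\right),\qquad C_4=C_4(p,d).
\]
Choose $\lambda\leq1/100$ with $1/\lambda\in4\Z$ so that $C_4\lambda^\delta\leq\eta/2$. Then choose $\e$ as above, and finally $C_2\geq\max(2/\e,\,2C_4C_\e\lambda^{-p}/\eta)$.
\end{proof}

\section{Tangency representations}\label{sec:tangency}

\subsection{Fat bodies}

In three or more dimensions, overlapping bodies can be made to pass through one another at a very fine scale. Together with Theorem \ref{thm:ply}, the next lemma proves Theorem \ref{thm:main1}(2).

\begin{lemma}
Let $d\geq3$, and let $G=(V,E)$ be finite. Suppose that $\{W_v:v\in V\}$ are $\alpha$-fat bodies of ply at most $N$, each a union of unit cubes, and that the bodies of adjacent vertices share a cube. Then $G$ is the tangency graph of interior-disjoint $\alpha'$-fat bodies, where $\alpha'=\alpha'(d,\alpha,N)>0$.
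\end{lemma}

\begin{proof}
In any subfamily, consider a body of least diameter $r$ and a point $x$ in it. Every body of the subfamily that meets this one occupies volume at least $\alpha(2r)^d$ in $B(x,2r)$, so there are at most $2^dN/\alpha$ of them. Hence the bodies can be colored greedily with $n:=\lceil2^dN/\alpha\rceil$ colors so that intersecting bodies have different colors.

For $1\leq i\leq n$, let $S_i\subseteq[0,1]^d$ be the union of the $d$ axis-parallel unit segments through the point $\frac i{n+1}(1,\ldots,1)$. A point of $S_i+\Z^d$ has at least $d-1$ coordinates congruent to $\frac i{n+1}$ modulo $1$. As $2(d-1)>d$, these periodic sets are pairwise disjoint. By general position, there are pairwise disjoint polygonal arcs $P_{ij}\subseteq(0,1)^d$, for $i<j$, such that $P_{ij}$ joins $S_i$ to $S_j$ and avoids every other $S_l$.

Divide $[0,1]^d$ into cubes of side $1/k$, and let $\hat S$ denote the union of the small cubes meeting a set $S$. Take $k=k(d,n)$ so large that $\hat P_{ij}\subseteq(0,1)^d$ and all the disjointness relations above persist for the thickened sets. Inside $\hat P_{ij}$, follow a facet-connected chain of small cubes from a cube of $\hat S_i$ to a cube of $\hat S_j$. Let $C_{ij}$ be the part of this chain before its first cube in $\hat S_j$.

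Suppose that $v$ has color $i$. In each unit cube $Q\subseteq W_v$, give $v$ the translate of $\hat S_i$. Also give it the translate of $C_{ij}$ whenever $Q\subseteq W_u$ for a neighbor $u$ of color $j>i$. The union $Y_v\subseteq W_v$ of these sets is connected through facets, so it is a body. Each unit cube belongs to at most one body $W_u$ of each color. It follows that the $Y_v$ are interior-disjoint, and that $Y_u$ meets $Y_v$ exactly when $uv\in E$.

Finally, let $x\in Y_v$ and $r\leq\diam Y_v$. If $r\leq2$, then $Y_v\cap B(x,r)$ contains a cube of side $r/(2k)$. If $r>2$, then every unit cube of $W_v$ that meets $B(x,r/2)$ lies in $B(x,r)$ and contains a small cube of $Y_v$. So $Y_v$ is $\alpha(4k)^{-d}$-fat.
\end{proof}

\subsection{Spheres}

Theorem \ref{thm:main2}(2) follows from part (1) and the next lemma. Filling segments with chains of equal spheres is taken from \cite[\S5]{EL21}. The extra dimension serves to keep the segments apart.

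\begin{lemma}
Let $d\geq2$. If $G$ is $A$-coarsely sphere-packed in $\R^d$, then $[G]_m$ is $M$-uniformly sphere-packed in $\R^{d+1}$, for some $m$ and $M$ depending only on $d$ and $A$.
\end{lemma}

\begin{proof}
Distances in this proof are Euclidean unless called hyperbolic, and constants depend only on $d$ and $A$. Regard $z_v:=(x_v,\rho_v)$ as a point of the upper half-space model of hyperbolic space, where
\[
\cosh d_{\mathbb H}(z_u,z_v)=1+\frac{\|z_u-z_v\|_2^2}{2\rho_u\rho_v}.
\]
This is at least $3$ for distinct vertices, and at most $1+A^2=:\cosh R$ for adjacent ones. Call $u,v$ \emph{close} if $d_{\mathbb H}(z_u,z_v)\leq2R+2$. By a volume bound, each vertex is close to boundedly many others. Close vertices satisfy $\rho_u\lesssim\rho_v$ and $\|z_u-z_v\|_2\lesssim\rho_v$.

Enumerate the vertices. In turn, choose $y_v$ within $\rho_v/4$ of $z_v$, and at distance at least $c\rho_v$ from the affine hull of any three or fewer earlier points $y_u$ with $u$ close to $v$. There are boundedly many such hulls, each of dimension at most $2<d+1$, so this is possible for a small constant $c>0$.

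Consider at most four pairwise close vertices, with largest radius $\rho$. After translation and division by $\rho$, their points $y_v$ lie in a fixed compact set of affinely independent configurations. Hence there is a constant $c'\in(0,1)$ such that, in the simplex they span, disjoint faces are at distance at least $c'\rho$, and edges with a common endpoint form an angle of at least $c'$.

Put a ball of radius $c'\rho_v/10$ at each $y_v$. For $uv\in E(G)$, divide the part of $[y_u,y_v]$ between the two end balls into $m-1$ equal segments, and use these as diameters of balls. The radii in this chain are comparable to $\rho_v/m$, and the tangencies along $[y_u,y_v]$ form a path with $m$ edges. It remains to exclude other intersections when $m$ is a large constant.

The hyperbolic ball of radius $R+1$ about $z_v$ is a Euclidean ball, hence convex. It contains the ball of radius $\rho_u/2$ about $z_u$ whenever $u$ is equal or adjacent to $v$. For large $m$, it therefore contains the ball of $v$ and all chains incident to $v$. So if two of our balls meet, the at most four vertices involved are pairwise close.

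In that case, balls belonging to disjoint faces of the simplex are separated by the distance bound. Two balls in different chains at a common vertex $v$ have centers at distance at least $c'\rho_v/10$ from $y_v$, on rays forming an angle of at least $c'$. They too are disjoint for large $m$. Thus the tangency graph is $[G]_m$, and tangent balls have comparable radii.
\end{proof}

\section{Eigenvalue bounds}\label{sec:converse}

The converse assertions in our theorems follow from a volume argument of the kind used in \cite{MTTV97,ST07,BS13}.

\begin{lemma}\label{lem:converse}
Let $d\geq2$, and let $\{W_v:v\in V(G)\}$ be $\alpha$-fat bodies in $\R^d$ such that almost every point lies in at most $k$ of them. Suppose that $\dist(W_u,W_v)\leq A\min(\diam W_u,\diam W_v)$ for every edge $uv$. Then $\K_d(G)\lesssim_d(1+A)^dk/\alpha$.
\end{lemma}

\begin{proof}
Let $H$ be an induced subgraph with $n$ vertices. Since $\gamma_d(H)\leq2^{d-1}$, we may assume that $a:=\lceil n/(2\cdot3^d)\rceil\geq2$. Pick distinct points $x_v\in W_v$ for $v\in V(H)$, and let $B(z,r)$ be a smallest ball containing at least $a$ of them. Then $r>0$. The ball $B(z,2r)$ is covered by $3^d$ balls of radius $2r/3$, so it contains at most $n/2$ of the points.

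Put $\phi(x):=\min(1,(2-|x-z|/r)_+)$ and $f(v):=\phi(x_v)$. Let $\omega(v):=(1+A)\min(1,\diam(W_v)/r)$ if $W_v$ meets $B(z,2r)$, and $\omega(v):=0$ otherwise. If $f$ differs across an edge $uv$, then one endpoint, say $v$, has $x_v\in B(z,2r)$. A point $y\in W_u$ nearest to $W_v$ satisfies $|\phi(x_v)-\phi(y)|\leq\omega(v)$ and $|\phi(y)-\phi(x_u)|\leq\omega(u)$. So $\omega$ controls $f$. By fatness,
\[
\sum_v\omega(v)^d\leq(1+A)^d\sum_v\frac{\vol(W_v\cap B(z,3r))}{\alpha(2r)^d}\leq\frac{3^d(1+A)^dk}\alpha,
\]
and the lemma follows from \eqref{eq:test}.
\end{proof}

Taking $A=0$ completes the proof of Theorem \ref{thm:main1}. Lemma \ref{lem:converse} also applies to an $A$-coarse sphere packing. In such a packing, the neighbors of $v$ have radii at least $\rho_v/A$ and centers within $A\rho_v$ of $x_v$, so the degrees are bounded. This completes the proof of Theorem \ref{thm:main2}.

\begin{proof}[Proof of Corollary \ref{cor:families}]
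For (1), we use the following form of the bound of \cite{BLR10}, given in \cite{Spa25}. Every $K_h$-minor-free graph with $n\geq2$ vertices has a nonzero function $f$ of mean zero and a function $y\geq0$ such that $|f(u)-f(v)|^2\leq y(u)+y(v)$ on edges and $\sum y\lesssim_h\frac1n\sum f^2$. The weight $\sqrt y$ controls $f$, so $\K_2\lesssim_h1$ on this class. Now apply Theorem \ref{thm:main1} with $p=2$ and $d=3$.

Part (2) follows from \eqref{eq:fiedler} and Theorem \ref{thm:main2}, with the same $p$ and $d$.

For (3), the degrees are at most $C$. Fix $p$ with $\max(k,1)<p<d$, and let $H$ be an induced subgraph with $n$ vertices. Put $L:=\lceil\log_2n\rceil$ and $R:=\lfloor(n/(2C))^{1/k}/L\rfloor$. We may assume that $k>0$ and that $n$ is large enough for $R\geq1$. Fix a vertex $o$ of $H$, and let $a_i$ be the number of vertices within distance $iR$ of $o$ in $H$. Then $a_L\leq n/2<2^L$, so $a_{i+1}\leq2a_i$ for some $i<L$.

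The function $v\mapsto\min(1,(i+1-d_H(o,v)/R)_+)$ is controlled by the weight equal to $1/R$ on the ball of radius $(i+1)R$ and zero elsewhere. By \eqref{eq:test}, we get $\gamma_p(H)\leq2^pR^{-p}\lesssim_{C,k,p}1/n$, because $p>k$. So $\K_p(G)\lesssim_{C,k,p}1$, and Theorem \ref{thm:main2} applies.
\end{proof}

\begin{thebibliography}{MTTV98}

\bibitem[AS16]{AS16}
N.~Alon and J.~H. Spencer. \emph{The Probabilistic Method}. Wiley, 4th edition, 2016.

\bibitem[BC11]{BC11}
I.~Benjamini and N.~Curien. On limits of graphs sphere packed in Euclidean space and applications. \emph{European J. Combin.}, 32(7):975--984, 2011.

\bibitem[BLR10]{BLR10}
P.~Biswal, J.~R. Lee, and S.~Rao. Eigenvalue bounds, spectral partitioning, and metrical deformations via flows. \emph{J. ACM}, 57(3), 2010.

\bibitem[BP11]{BP11}
I.~Benjamini and P.~Papasoglu. Growth and isoperimetric profile of planar graphs. \emph{Proc. Amer. Math. Soc.}, 139(11):4105--4111, 2011.

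\bibitem[BS13]{BS13}
I.~Benjamini and O.~Schramm. Lack of sphere packing of graphs via nonlinear potential theory. \emph{J. Topol. Anal.}, 5(1):1--11, 2013.

\bibitem[Car13]{Car13}
M.~Carrasco Piaggio. On the conformal gauge of a compact metric space. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 46(3):495--548, 2013.

\bibitem[DGL$^+$22]{DGL22}
Z.~Dvo\v r\'ak, D.~Gon\c calves, A.~Lahiri, J.~Tan, and T.~Ueckerdt. On comparable box dimension. In \emph{38th International Symposium on Computational Geometry}, 2022.

\bibitem[DN19]{DN19}
Z.~Dvo\v r\'ak and S.~Norin. Treewidth of graphs with balanced separations. \emph{J. Combin. Theory Ser. B}, 137:137--144, 2019.

\bibitem[EL21]{EL21}
F.~Ebrahimnejad and J.~R. Lee. Non-existence of annular separators in geometric graphs. arXiv:2107.09790, 2021.

\bibitem[FF60]{FF60}
H.~Federer and W.~H. Fleming. Normal and integral currents. \emph{Ann. of Math.}, 72:458--520, 1960.

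\bibitem[HM25]{HM25}
D.~Hume and J.~M. Mackay. Connecting conformal dimension and Poincar\'e profiles. arXiv:2511.10469, 2025.

\bibitem[HMT20]{HMT20}
D.~Hume, J.~M. Mackay, and R.~Tessera. Poincar\'e profiles of groups and spaces. \emph{Rev. Mat. Iberoam.}, 36(6):1835--1886, 2020.

\bibitem[HQ17]{HQ17}
S.~Har-Peled and K.~Quanrud. Approximation algorithms for polynomial-expansion and low-density graphs. \emph{SIAM J. Comput.}, 46(6):1712--1744, 2017.

\bibitem[KL04]{KL04}
S.~Keith and T.~Laakso. Conformal Assouad dimension and modulus. \emph{Geom. Funct. Anal.}, 14(6):1278--1321, 2004.

\bibitem[KL07]{KL07}
R.~Krauthgamer and J.~R. Lee. The intrinsic dimensionality of graphs. \emph{Combinatorica}, 27(5):551--585, 2007.

\bibitem[Koe36]{Koe36}
P.~Koebe. Kontaktprobleme der konformen Abbildung. \emph{Ber. S\"achs. Akad. Wiss. Leipzig, Math.-Phys. Kl.}, 88:141--164, 1936.

\bibitem[Lee17]{Lee17}
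J.~R. Lee. Separators in region intersection graphs. In \emph{8th Innovations in Theoretical Computer Science Conference}, 2017.

\bibitem[Lee18]{Lee18}
J.~R. Lee. Discrete uniformizing metrics on distributional limits of sphere packings. \emph{Geom. Funct. Anal.}, 28(4):1091--1130, 2018.

\bibitem[LP09]{LP09}
L.~Levine and Y.~Peres. Strong spherical asymptotics for rotor-router aggregation and the divisible sandpile. \emph{Potential Anal.}, 30(1):1--27, 2009.

\bibitem[MTTV97]{MTTV97}
G.~L. Miller, S.-H. Teng, W.~Thurston, and S.~A. Vavasis. Separators for sphere-packings and nearest neighbor graphs. \emph{J. ACM}, 44(1):1--29, 1997.

\bibitem[MTTV98]{MTTV98}
G.~L. Miller, S.-H. Teng, W.~Thurston, and S.~A. Vavasis. Geometric separators for finite-element meshes. \emph{SIAM J. Sci. Comput.}, 19(2):364--386, 1998.

\bibitem[Roc05]{Roc05}
S.~Roch. Bounding fastest mixing. \emph{Electron. Commun. Probab.}, 10:282--296, 2005.

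\bibitem[RS86]{RS86}
N.~Robertson and P.~D. Seymour. Graph minors. II. Algorithmic aspects of tree-width. \emph{J. Algorithms}, 7(3):309--322, 1986.

\bibitem[Spa25]{Spa25}
J.~Spalding-Jamieson. Reweighted spectral partitioning works: A simple algorithm for vertex separators in special graph classes. arXiv:2506.01228, 2025.

\bibitem[ST07]{ST07}
D.~A. Spielman and S.-H. Teng. Spectral partitioning works: Planar graphs and finite element meshes. \emph{Linear Algebra Appl.}, 421(2--3):284--305, 2007. Preliminary version in FOCS 1996.

\end{thebibliography}
\end{document}
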